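\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}

\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\qlin}{\sim_{\mathbb{Q}}}
\newcommand{\nvol}{\widehat{\mathrm{vol}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Nklt}{Nklt}

\title{Birationally superrigid weighted complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

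\begin{document}

\begin{abstract}
We prove that every smooth well formed Fano weighted complete
intersection of index one and dimension at least $600$ is
birationally superrigid, whatever its weights, degrees and
codimension. This settles a conjecture of Pukhlikov for all but
finitely many families. We also find all canonical Fano models of
these varieties and all their fibrations whose fibers are not of
general type, and we extend these results to mildly singular
varieties.
\end{abstract}

\maketitle

\section{Introduction.}
\label{sec:intro}

Iskovskikh and Manin proved the nonrationality of a smooth quartic
3-fold\footnote{We work over $\mathbb{C}$. Varieties are
irreducible, and they are projective unless stated otherwise.} by
showing that a movable linear system on it cannot be very singular
(see \cite{IsMa71}). Their argument gives the following much
stronger property.

\begin{definition}
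\label{def:superrigid}
Let $X$ be a Fano variety of Picard rank $1$ with terminal
$\QQ$-factorial singularities. We call $X$ birationally superrigid
if it is not birational to a fibration\footnote{The base and the
general fiber of a fibration are irreducible and of positive
dimension.} into varieties of Kodaira dimension $-\infty$, and every
birational map from $X$ to a Fano variety of Picard rank $1$ with
terminal $\QQ$-factorial singularities is an isomorphism.
\end{definition}

The main source of examples is the class of complete intersections
$$
X=X_{d_1,\ldots,d_k}\subset\PP=\PP(a_0,\ldots,a_{n+k})
$$
in well formed weighted projective spaces. Such a variety is called
well formed if it meets $\Sing(\PP)$ in codimension at least $2$.
If it is also smooth, then it does not meet $\Sing(\PP)$ at all (see
Proposition~2.11 in \cite{PrSh}). We write $H$ for the class of
$\OO_X(1)$. Then $-K_X\sim rH$, where the number
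$r=\sum a_i-\sum d_j$ is called the index. The following is the
superrigidity part of Conjecture~1 in \cite{Pu11}.

\begin{conjecture}[Pukhlikov]
\label{conj:Pukhlikov}
A smooth Fano weighted complete intersection of index $1$ and
dimension $n\ge 5$ is birationally superrigid.
\end{conjecture}

For hypersurfaces in $\PP^{n+1}$ this is known (see \cite{dF13} and
the references there). Pukhlikov proved it for \emph{general}
members of large classes of ordinary complete intersections,
iterated double covers and cyclic covers (see \cite{Pu11},
\cite{Pu03}, \cite{Pu04}). Cheltsov proved it for all cyclic triple
covers of projective spaces, and he allowed the branch divisor to
have nodes (see \cite{Ch04}). Following the work \cite{Su17} of
Suzuki, Zhuang proved it for all smooth complete intersections of
codimension $k$ in $\PP^{n+k}$ with $n\ge 10k$ (see \cite{Zh20}).
A restriction on the codimension is inherent in this approach,
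because it starts from a bound for multiplicities along
subvarieties of dimension at least $2k$, while $k$ can be as large
as $n$.

Our main result needs no generality assumption and no restriction
on the weights, the degrees or the codimension.

\begin{theorem}
\label{thm:main}
Let $X$ be a smooth well formed Fano weighted complete intersection
of index $1$ and dimension $n\ge 600$. Then $X$ is birationally
superrigid. In particular, $X$ is nonrational and the group
$\mathrm{Bir}(X)=\mathrm{Aut}(X)$ is finite.
\end{theorem}

In each dimension there are finitely many families of such
varieties (see \cite{PrSh}). Thus Conjecture~\ref{conj:Pukhlikov}
holds outside of finitely many families. We prove nothing about the
dimensions $5\le n<600$.

Cheltsov conjectured in \cite{Ch04} that a smooth Fano $n$-fold with
Picard group $\mathbb{Z}$ is birationally rigid if
$(-K_X)^n\le 2(n-1)$, and birationally superrigid if $(-K_X)^n=1$.
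Either condition forces the index to be $1$. Hence
Theorem~\ref{thm:main} proves both conjectures for weighted complete
intersections of dimension $n\ge 600$. It does not address them for
other Fano varieties.

\begin{example}
\label{ex:sextics}
Let $X$ be a smooth well formed complete intersection of $k$ sextics
in $\PP(1^{k+1},2^k,3^k)$. General sextics give such a variety by
the Bertini theorem. Then $n=2k$, $r=1$ and $(-K_X)^n=1$. The
codimension of $X$ is $n/2$, and the base locus of $|-K_X|$ has
dimension $n/2-1$. Every such $X$ with $k\ge 300$ is birationally
superrigid.
\end{example}

It is also shown in \cite{Ch04} that a nodal cyclic triple space of
index $1$ has no elliptic structures and no other Fano models with
canonical singularities. In our situation we have the following
classification.

\begin{theorem}
\label{thm:second}
Let $X$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
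\item Every birational map from $X$ to a Fano variety with canonical
singularities is an isomorphism.
\item Let $X\dashrightarrow B$ be a rational map that is birational
to a fibration whose general fiber is not of general type. Then, up
to a birational map of $B$, it is given by a pencil in $|-K_X|$. In
particular, $X$ is not birational to an elliptic fibration.
\end{enumerate}
\end{theorem}

Our method tolerates a singular locus whose dimension grows linearly
with $n$. The normalized volume of an $n$-dimensional Kawamata log
terminal (klt) singularity $x\in X$ can be defined as
$$
\nvol(x,X)=\inf_{\mathfrak{a}}\ \lct_x(\mathfrak{a})^n e(\mathfrak{a}),
$$
where $\mathfrak{a}$ runs through the $\mathfrak{m}_x$-primary
ideals, $\lct$ is the log canonical threshold and $e$ is the
Hilbert--Samuel multiplicity (see \cite{Liu18}). It equals $n^n$ at a
smooth point. We put
$$
s=\dim\Sing(X)+1,
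$$
so that $s=0$ when $X$ is smooth.

\begin{theorem}
\label{thm:third}
Let $0<\kappa\le 1$, and let $X$ be a Fano weighted complete
intersection of index $1$ and dimension $n$ that has klt
singularities and does not meet $\Sing(\PP)$. Suppose that
$\nvol(x,X)\ge(\kappa n)^n$ for all $x\in X$, and that
$s+4\le 10^{-7}\kappa^6n$. Then $X$ is factorial and terminal, and
the conclusions of Theorems~\ref{thm:main} and \ref{thm:second} hold
for $X$.
\end{theorem}

Normalized volumes were first applied to superrigidity by Liu and
Zhuang, who treated singular complete intersections in ordinary
projective space (see \cite{LZ}). Their results on points of
multiplicity close to $n$ do not follow from Theorem~\ref{thm:third}.

\begin{example}
\label{ex:cyclic}
Let $X\to\PP^n$ be a cyclic cover of degree $p$ branched over a
hypersurface $S$ of degree $pa$, where $n=(p-1)a$. Suppose that the
pair $(\PP^n,S)$ is log canonical. Then the log discrepancies of
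$(\PP^n,\frac{p-1}{p}S)$ are at least $1/p$ times those of $\PP^n$.
Hence $X$ is klt, and $\nvol(x,X)\ge(n/p)^n$ by the finite degree
formula (Theorem~1.3 in \cite{XZ}). So $X$ is birationally
superrigid whenever $\dim\Sing(S)+5\le 10^{-7}p^{-6}n$.
\end{example}

All these theorems come from one inequality, which holds for any
index. For a prime divisor $E$ over $X$, let $A(E)$ be its log
discrepancy with respect to $X$. We say that a pair $(X,\Delta)$ is
\emph{klt in codimension $t$} if its non-klt locus $\Nklt(X,\Delta)$
has codimension greater than $t$.

\begin{theorem}
\label{thm:threshold}
Let $X$ be a Fano weighted complete intersection of index $r$ and
dimension $n$ that has klt singularities and does not meet
$\Sing(\PP)$. Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $X$ is smooth, and $C=12$;
\item[(b)] $s\le n/3$, $\nvol(x,X)\ge(\kappa n)^n$ for some
$0<\kappa\le 1$ and all $x\in X$, and $C=(10/\kappa)^3$.
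\end{itemize}
Let $\Delta\qlin tH$ be an effective $\QQ$-divisor such that
$(X,\Delta)$ is klt in codimension $t$. Let $u$ be an integer such
that $u>t$, $u\ge r$ and $2u+s<n$. Then
$$
\ord_E(\Delta)\le\Bigl(1+C\sqrt{\frac{2u+s}{n}}\Bigr)A(E)
$$
for every prime divisor $E$ over $X$.
\end{theorem}

For example, we get the following conditional superrigidity in
higher index (cf.\ the appendix to \cite{Zh20}).

\begin{corollary}
\label{cor:higher}
Let $X$ be a smooth well formed Fano weighted complete intersection
of index $r$ and dimension $n\ge 400(r+1)^3$. Let
$\mathcal{M}\subset|mH|$ be a linear system whose base locus has
codimension at least $r+1$. Then the pair
$(X,\frac{r}{m}\mathcal{M})$ is canonical.
\end{corollary}

Let us describe the proof of Theorem~\ref{thm:threshold}. We first
show that a subvariety of small codimension in $X$ cannot have a
very negative canonical class. Therefore the Minimal Model Program
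for a suitable adjoint divisor does not touch such subvarieties.
This turns a divisor $\Delta$ with $\ord_E(\Delta)>A(E)$ into a
linear system that vanishes along $E$ and has a base locus of large
codimension. We add a general member of this system to $\Delta$ and
repeat. After about $n/2$ steps the difference $\ord_E(\Delta)-A(E)$
has been multiplied by a factor of order $\sqrt{n/(2u+s)}$, and the
B\'ezout theorem bounds the result. No base point freeness of $|H|$
is needed.

Several ingredients are borrowed. The idea of studying the pair
$(X,2M)$ for a movable boundary $M\qlin-K_X$ comes from \cite{dF13}
and \cite{Zh20}. The uniruledness of exceptional loci and of base
loci of adjoint divisors goes back to \cite{Ka91}, \cite{Tak08} and
\cite{BBP}, and Proposition~\ref{prop:adjoint} uses a quantitative
form of it. Proposition~\ref{prop:Fujita} bounds what is called the
Fujita invariant of a subvariety (cf.\ \cite{HJ}).
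Lemma~\ref{lem:forms} uses the resolution from the classical proof
of the vanishing of twisted forms on complete intersections. The
iteration resembles the cutting down of log canonical centers in
\cite{AS}.

\section{Preliminary results.}
\label{sec:prelim}

The following notation is used in the rest of the paper. We have
$X=\mathrm{Proj}(R)$, where
$$
R=\mathbb{C}[x_0,\ldots,x_{n+k}]/(f_1,\ldots,f_k),
$$
$\deg(x_i)=a_i$, and the $f_j$ form a regular sequence of homogeneous
polynomials of degrees $d_j$. Since $X$ does not meet $\Sing(\PP)$,
the group $\mathbb{C}^*$ acts freely on $\mathrm{Spec}(R)$ away from
the origin, and this is the only property of the embedding that we
need. If some $f_j$ contains a variable as a monomial, we can
eliminate this variable and this equation without changing $R$ or
$r$. So we assume that \emph{no $f_j$ has a linear term}. In
particular, $d_j\ge 2$.

The divisor $H$ is ample and Cartier, and $K_X\sim-rH$ with $r\ge 1$.
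The variety $X$ is Gorenstein and klt, hence canonical. Let
$U=X\setminus\Sing(X)$. Pull backs of $H$ under morphisms are again
denoted by $H$. We use the terminology of \cite{KM}.

We need three known results. The first one is the subadjunction
theorem of Kawamata (see \cite{Ka98}). In the form below it follows
from Theorem~1.2 in \cite{FH}, because the sum of the nef moduli
part and the pull back of an ample divisor is big.

\begin{theorem}
\label{thm:subadjunction}
Let $Y$ be a normal variety and $\Gamma$ an effective $\QQ$-divisor
such that $K_Y+\Gamma$ is $\QQ$-Cartier. Suppose that $(Y,\Gamma)$ is
log canonical at the generic point of a subvariety $W$, and that $W$
is a log canonical center. Let $\nu\colon V\to W$ be the
normalization, and let $P$ be an ample $\QQ$-divisor on $Y$. Then
$$
K_V+B\qlin\nu^*(K_Y+\Gamma+P)
$$
for some effective $\QQ$-divisor $B$ on $V$.
\end{theorem}

The second one is contained in Corollaries~1.3.3, 1.4.2 and 3.9.2 of
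\cite{BCHM}.

\begin{theorem}
\label{thm:MMP}
Let $(Y,\Gamma)$ be a $\QQ$-factorial klt pair with $\Gamma$ big.
Then some $(K_Y+\Gamma)$-Minimal Model Program terminates. If
$K_Y+\Gamma$ is pseudoeffective, then it becomes semiample on the
last model. Otherwise the last model is a Mori fiber space. The same
holds over a base.
\end{theorem}

The third one collects properties of log canonical thresholds. Its
first part follows from the summation formula for multiplier ideals
(see \cite{Ta06}). Its second part consists of inversion of
adjunction and the main inequality of \cite{dFEM}.

\begin{theorem}
\label{thm:lct}
Let $x$ be a klt point of an $n$-dimensional variety, and let
$\mathfrak{a},\mathfrak{b}\subset\mathfrak{m}_x$ be nonzero ideals.
\begin{enumerate}
\item One has
$\lct_x(\mathfrak{a}+\mathfrak{b})\le\lct_x(\mathfrak{a})+\lct_x(\mathfrak{b})$
and $\lct_x(\mathfrak{m}_x)\le n$.
\item If $x$ is a smooth point, then $\lct_x(\mathfrak{a})$ does not
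increase under restriction to a smooth germ through $x$. If in
addition $\mathfrak{a}$ is $\mathfrak{m}_x$-primary, then
$\lct_x(\mathfrak{a})^ne(\mathfrak{a})\ge n^n$.
\end{enumerate}
\end{theorem}

The weights and degrees enter our estimates only through the
following bound, which is an equality in Example~\ref{ex:sextics}.

\begin{lemma}
\label{lem:degrees}
One has $d_1\cdots d_k\le 6^{n/2}$.
\end{lemma}

\begin{proof}
For $h\ge 2$, consider the coordinate subspace with coordinates
$x_i$ such that $h\mid a_i$. It meets $\mathrm{Spec}(R)$ only at the
origin, because the action is free. If $f_j$ does not vanish
identically on this subspace, then $h\mid d_j$, and $h\ne d_j$
because $f_j$ has no linear term. Hence
$$
\#\{i: h\mid a_i\}\le\#\{j: h\mid d_j,\ h\ne d_j\}.
$$
Multiply by the Euler function $\varphi(h)$ and sum over $h\ge 2$.
We get $\sum(a_i-1)\le\sum(d_j-1-\varphi(d_j))$, which means that
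$$
\sum_{j=1}^k\varphi(d_j)\le n+1-r\le n.
$$
Finally, $d\le 6^{\varphi(d)/2}$ for all $d\ge 2$. This is clear for
$d\le 6$. For $d>6$ we have $\varphi(d)\ge 4$ and
$d\le\varphi(d)^2\le 6^{\varphi(d)/2}$.
\end{proof}

\begin{lemma}
\label{lem:mult}
Let $Z\subset X$ be a subscheme of codimension $c\ge 0$ that is cut
out by $c$ divisors in $|mH|$. Then $\mult_x(Z)\le m^c6^{n/2}$ for
every $x\in Z$.
\end{lemma}

\begin{proof}
Away from the origin, the affine cone $\hat{Z}$ is a
$\mathbb{C}^*$-bundle over $Z$. So $\mult_x(Z)$ is the multiplicity of
$\hat{Z}$ at a point over $x$. The scheme $\hat{Z}$ is a complete
intersection in an affine space, and its equations have ordinary
degrees at most $d_1,\ldots,d_k,m,\ldots,m$. Cut it by a general
affine subspace of complementary dimension through this point, and
apply the B\'ezout inequality and Lemma~\ref{lem:degrees}.
\end{proof}

\begin{lemma}
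\label{lem:Bezout}
Suppose that condition \textup{(a)} or \textup{(b)} of
Theorem~\ref{thm:threshold} holds. Let $\mathcal{L}\subset|mH|$ be a
linear system whose base locus has codimension at least $(n-s)/2$.
Then
$$
\ord_E(\mathcal{L})\le\frac{Cm}{n}A(E)
$$
for every prime divisor $E$ over $X$.
\end{lemma}

\begin{proof}
Let $\mathfrak{b}$ be the base ideal of $\mathcal{L}$, let $x$ be a
base point, and put $\tau=\lct_x(\mathfrak{b})$. We must show that
$m\tau\ge n/C$. Put $c=\lceil(n-s)/2\rceil$. Then $c$ general members
of $\mathcal{L}$ cut out a subscheme $Z$ of codimension $c$. Let
$g_1,\ldots,g_c$ be their local equations, and let
$z_1,\ldots,z_{n-c}$ be general elements of $\mathfrak{m}_x$. Since
$X$ is Cohen--Macaulay, Lemma~\ref{lem:mult} gives
$$
\mathrm{length}\ \OO_{X,x}/(g_1,\ldots,g_c,z_1,\ldots,z_{n-c})
=\mult_x(Z)\le m^c6^{n/2}.
$$

In case (a), apply Theorem~\ref{thm:lct}(2) to the restriction of
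$(g_1,\ldots,g_c)$ to the smooth $c$-dimensional germ
$z_1=\cdots=z_{n-c}=0$. We obtain
$m\tau\ge c\cdot 6^{-n/(2c)}\ge n/12$.

In case (b), put $p=\lceil n/\tau\rceil$ and
$\mathfrak{a}=\mathfrak{b}+\mathfrak{m}_x^p$. By
Theorem~\ref{thm:lct}(1) we have $\tau\le n$, so that $p\le 2n/\tau$,
and also $\lct_x(\mathfrak{a})\le\tau+n/p\le 2\tau$. The ideal
$\mathfrak{a}$ contains all $g_i$ and all $z_i^p$, so
$e(\mathfrak{a})\le p^{n-c}m^c6^{n/2}$. Therefore
$$
(\kappa n)^n\le(2\tau)^n\Bigl(\frac{2n}{\tau}\Bigr)^{n-c}m^c6^{n/2}
\le(10n)^n\Bigl(\frac{m\tau}{n}\Bigr)^c.
$$
Since $c\ge n/3$, we get $m\tau/n\ge(\kappa/10)^3$.
\end{proof}

\section{Subvarieties of small codimension.}
\label{sec:subvarieties}

The aim of this section is to bound from below the canonical class
of a subvariety of $X$ in terms of its codimension.

The Jacobian matrix of $f_1,\ldots,f_k$ gives an exact sequence
$$
0\to\mathcal{N}=\bigoplus_j\OO_U(-d_j)\to
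\mathcal{V}=\bigoplus_i\OO_U(-a_i)\to\mathcal{E}\to 0
$$
of vector bundles on $U$, and $\Omega^1_U$ is the kernel of the
contraction $\mathcal{E}\to\OO_U$ with the Euler vector field. Hence
for every $c\ge 1$ the bundle $\Omega^c_U$ is a subbundle of
$\Lambda^c\mathcal{E}$, and there is an exact sequence of vector
bundles
\begin{equation}
\label{eq:Koszul}
0\to\mathcal{K}_c\to\cdots\to\mathcal{K}_0\to\Lambda^c\mathcal{E}\to 0,
\qquad
\mathcal{K}_i=\mathrm{Sym}^i\mathcal{N}\otimes\Lambda^{c-i}\mathcal{V}.
\end{equation}
Here $\mathcal{K}_i$ is a direct sum of line bundles $\OO_U(-m)$ with
$m\ge c+i$.

Let $V$ be a normal quasi-projective variety of dimension $n-c$, and
let $g\colon V\to U$ be a morphism that is birational onto its image.
Let $B$ be an effective $\QQ$-divisor on $V$ such that $K_V+B$ is
$\QQ$-Cartier. Fix divisors in the classes $K_V$ and $H$, and put
$$
D=K_V+B+rH.
$$
The dual of $\Omega^{n-c}_U$ is $\Omega^c_U(rH)$. So the natural map
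$g^*\Omega^{n-c}_U\to\OO_V(K_V)$ gives a nonzero rational section
$\sigma$ of $g^*\Omega^c_U$ whose poles are bounded by $K_V+rH$, and
hence by $D$. This means that $\mathrm{div}(\phi)+D\ge 0$ for every
nonzero coordinate $\phi$ of $\sigma$ in a local frame. Let
$V^\circ\subset V\setminus\mathrm{Supp}(D)$ be a dense open subset on
which $\sigma$ has no zeros.

\begin{lemma}
\label{lem:forms}
Let $S\subset V$ be a projective subvariety that meets $V^\circ$ and
has dimension greater than $c$. Then $(cH-D)|_S$ is not ample.
\end{lemma}

\begin{proof}
Let $\mu\colon\tilde{S}\to S$ be a resolution such that $\mu^*D$ has
simple normal crossing support. The divisors $\mathrm{div}(\phi)+D$
are effective and $\QQ$-Cartier, so their pull backs to $\tilde{S}$
are effective whenever $\phi|_S\ne 0$. Thus $\sigma$ gives a nonzero
section
\begin{equation}
\label{eq:section}
\sigma_S\in H^0\bigl(\tilde{S},\
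\mu^*g^*\Lambda^c\mathcal{E}\otimes\OO_{\tilde{S}}(\lfloor\mu^*D\rfloor)\bigr).
\end{equation}
Suppose that $(cH-D)|_S$ is ample. Then $mH-\mu^*D$ is nef and big for
$m\ge c$. By the Kawamata--Viehweg vanishing theorem,
$$
H^i\bigl(\tilde{S},\OO_{\tilde{S}}(\lfloor\mu^*D\rfloor-mH)\bigr)=0
$$
for all $m\ge c$ and all $i<\dim(S)$, in particular for $i\le c$.
The pull back of \eqref{eq:Koszul} now shows that the group in
\eqref{eq:section} is zero, which is a contradiction.
\end{proof}

\begin{lemma}
\label{lem:centers}
Let $\Delta\qlin tH$ be an effective $\QQ$-divisor on $X$, and let $W$
be an irreducible component of $\Nklt(X,\Delta)$ of codimension $c$.
If $2c+s<n$, then $c\le t$.
\end{lemma}

\begin{proof}
Suppose that $c>t$. Multiplying $\Delta$ by its log canonical
threshold at the generic point of $W$, we may assume that
$(X,\Delta)$ is log canonical there and $W$ is a log canonical center.
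Let $\bar{V}$ be the normalization of $W$, and take a rational number
$0<\epsilon<c-t$. Theorem~\ref{thm:subadjunction} gives $B\ge 0$ such
that
$$
D=K_{\bar{V}}+B+rH\qlin(t+\epsilon)H,
$$
so that $cH-D$ is ample. Let $V\subset\bar{V}$ be the preimage of $U$.
We have $\dim(\bar{V})\ge c+1$, and $\bar{V}\setminus V$ is empty or
has codimension at least $n-c-s+1\ge c+2$. So a general complete
intersection $S\subset\bar{V}$ of dimension $c+1$ lies in $V$ and
meets $V^\circ$. This contradicts Lemma~\ref{lem:forms}.
\end{proof}

\begin{proposition}
\label{prop:Fujita}
Let $W\subset X$ be a subvariety of codimension $c\ge 1$ that is not
contained in $\Sing(X)$, and let $\tilde{W}\to W$ be a resolution. Let
$j$ be an integer such that $j\ge c+s+1$ and $j\ge r$. Then
$K_{\tilde{W}}+jH$ is pseudoeffective.
\end{proposition}

\begin{proof}
We use the following standard fact twice.
\begin{itemize}
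\item[$(*)$] Let $L$ be a nef and big Cartier divisor on a smooth
variety $F$. If $H^0(F,K_F+iL)=0$ for $i=1,\ldots,j$, then
$\dim(F)\ge j$.
\end{itemize}
Indeed, for $i\ge 1$ the number $h^0(K_F+iL)=\chi(K_F+iL)$ is a
polynomial in $i$ of degree $\dim(F)$.

Suppose that $K_{\tilde{W}}+jH$ is not pseudoeffective. The divisor
$jH$ is semiample and big on $\tilde{W}$, so it is $\QQ$-linearly
equivalent to a klt boundary. By Theorem~\ref{thm:MMP}, the Minimal
Model Program gives a birational contraction
$\tilde{W}\dashrightarrow Y$ to a $\QQ$-factorial Mori fiber space
$Y\to Z$. Let $H_Y$ be the push forward of $H$, and let $\Phi$ be a
general fiber. Then $-(K_Y+jH_Y)$ is ample on $\Phi$. So is $H_Y$,
because it is big and the relative Picard rank is $1$.

Let $g\colon Y\dashrightarrow X$ be the induced map and $I\subset Y$
its indeterminacy locus. On $Y\setminus I$ we have $H_Y=g^*H$. Take a
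resolution $q\colon T\to Y$ that dominates $\tilde{W}$. The steps of
the program are $(K_{\tilde{W}}+jH)$-negative and $\tilde{W}$ is
smooth, so $K_T+jH-q^*(K_Y+jH_Y)$ is effective and $q$-exceptional.
By the negativity lemma, so is $q^*H_Y-H$. Hence
\begin{equation}
\label{eq:exceptional}
K_T+iH-q^*(K_Y+iH_Y)\ \text{is effective and $q$-exceptional for}\ i\le j.
\end{equation}

\emph{The locus $I$ has codimension at least $j+1$.}
Let $I_0$ be a component of $I$. Since $Y$ is $\QQ$-factorial, the
projection from the normalized graph of $g$ to $Y$ has a divisorial
exceptional locus. So the graph contains a prime divisor that maps
onto $I_0$, and $H$ is ample on the fibers of this map. We may assume
that its proper transform $G\subset T$ is smooth. For $1\le i\le j$ we
have $R^1q_*\OO_T(K_T+iH)=0$ by the relative Kawamata--Viehweg
theorem, and
$$
q_*\OO_T(K_T+iH)=q_*\OO_T(K_T+G+iH)=\OO_Y(K_Y+iH_Y)
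$$
by \eqref{eq:exceptional}. Thus $q_*\OO_G(K_G+iH)=0$. Applying $(*)$
to a component of a general fiber of $G\to I_0$, we get
$\mathrm{codim}(I_0)-1\ge j$.

\emph{One has $\dim(\Phi)\ge j$.}
For $i\le j$ the divisor $-(K_Y+iH_Y)$ is ample on $\Phi$, so
$K_T+iH$ has no sections on $q^{-1}(\Phi)$. The divisor $H$ is nef and
big on $q^{-1}(\Phi)$, and $(*)$ applies.

\emph{Put $V=g^{-1}(U)\subset Y\setminus I$. Then $\Phi\setminus V$
has codimension at least $c+2$ in $\Phi$.}
Since $\Phi$ is general, $I\cap\Phi$ has codimension at least
$j+1\ge c+2$ in $\Phi$. Suppose that $\Phi\setminus V$ has a component
$P$ of codimension at most $c+1\le j-s$. Then $P\not\subset I$, the
map $g$ sends $P\setminus I$ to $\Sing(X)$, and
$$
\dim(P)\ge\dim(\Phi)-j+s\ge s.
$$
Moreover, $P\cap I$ has codimension at least $s+1$ in $P$. So a
general complete intersection of dimension $s$ in $P$ misses $I$. The
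map $g$ is finite on it, because $H_Y$ is ample on $\Phi$. This is
impossible, since $\dim\Sing(X)=s-1$.

We conclude that a general complete intersection $S\subset\Phi$ of
dimension $c+1\le j$ lies in $V$ and meets $V^\circ$. Take $B=0$ and
$D=K_V+rH$. Then
$$
cH-D=-(K_Y+jH_Y)+(j+c-r)H_Y
$$
is ample on $S$, which contradicts Lemma~\ref{lem:forms}.
\end{proof}

\section{Adjoint linear systems.}
\label{sec:adjoint}

We now convert a singular divisor into a singular linear system with
a small base locus.

\begin{proposition}
\label{prop:adjoint}
Let $c$ be an integer with $r\le c\le n-s$. Let $\Delta\qlin tH$ be an
effective $\QQ$-divisor such that $(X,\Delta)$ is klt in codimension
$c$. Then for all sufficiently large and divisible $m$ there is a
linear system
$$
\mathcal{L}\subset|m(t+c+s+1-r)H|
$$
whose base locus has codimension greater than $c$, and such that
$$
\ord_E(\mathcal{L})\ge m\bigl(\ord_E(\Delta)-A(E)\bigr)
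$$
for every prime divisor $E$ over $X$.
\end{proposition}

The proof occupies the rest of the section. Put $j=c+s+1$ and
$U_0=U\setminus\Nklt(X,\Delta)$. Then $X\setminus U_0$ has codimension
greater than $c$. We start with a version of the usual dlt
modification.

\begin{lemma}
\label{lem:model}
There are a birational morphism $f\colon Y\to X$, a $\QQ$-factorial
klt pair $(Y,\Gamma)$ and an effective $\QQ$-divisor $N$ such that
$$
K_Y+\Gamma+N=f^*(K_X+\Delta),
$$
the morphism $f$ is an isomorphism over $U_0$, and $N$ does not meet
$f^{-1}(U_0)$.
\end{lemma}

\begin{proof}
On a log resolution of $(X,\Delta)$, write the pull back of
$K_X+\Delta$ as $K+\Delta'$. Choose a rational number $0<\theta<1$
that exceeds all coefficients of $\Delta'$ that are less than $1$. Let
$\Gamma'$ have coefficient $\theta$ along every exceptional prime
divisor. Along every other prime divisor, let its coefficient be the
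minimum of $\theta$ and the coefficient of $\Delta'$. Let
$(Y,\Gamma)$ be the result of the $(K+\Gamma')$-Minimal Model Program
over $X$, and define $N$ by the required equality.

The divisor $-N$ is $f$-nef and $f_*N\ge 0$, so $N\ge 0$ by the
negativity lemma. By the choice of $\theta$, every $f$-exceptional
prime divisor and every component of $N$ has coefficient at least $1$
in $\Delta'$. So all of them lie over $\Nklt(X,\Delta)$. The
exceptional locus of $f$ is divisorial over the smooth variety $U$,
hence $f$ is an isomorphism over $U_0$.
\end{proof}

Put $L=K_Y+\Gamma+jH$. This divisor is pseudoeffective, because $X$ is
canonical and $j\ge r$. The divisor $\Gamma+jH$ is $\QQ$-linearly
equivalent to a big klt boundary. So Theorem~\ref{thm:MMP} gives a
sequence of $L$-negative divisorial contractions and flips
$$
Y=Y_0\dashrightarrow Y_1\dashrightarrow\cdots\dashrightarrow Y_l
$$
such that $L$ becomes semiample on $Y_l$. Let $\Gamma_i$, $H_i$, $L_i$
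be the push forwards of $\Gamma$, $H$, $L$ to $Y_i$. The pairs
$(Y_i,\Gamma_i)$ are $\QQ$-factorial and klt. Let
$\psi_i\colon Y_i\to Z_i$ be the extremal contraction of the $i$-th
step. Starting from $U_0$, let $U_{i+1}$ be the complement in $U_i$ of
the exceptional locus of $\psi_i$. Then $U_i$ is an open subset of both
$X$ and $Y_i$.

\begin{lemma}
\label{lem:steps}
Every component of the exceptional locus of $\psi_i$ that meets $U_i$
has codimension greater than $c$.
\end{lemma}

\begin{proof}
Suppose that $W$ is such a component of codimension at most $c$. The
preimage of $\psi_i(W)$ lies in the exceptional locus, so $W$ is a
component of this preimage. Take a linear system on $Z_i$ whose base
locus is $\psi_i(W)$, and pull back the sum of sufficiently many of
its general members. Multiply the result by its log canonical
threshold with respect to $(Y_i,\Gamma_i)$ at the generic point of
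$W$. We get an effective $\psi_i$-trivial $\QQ$-divisor $\Theta$ such
that $(Y_i,\Gamma_i+\Theta)$ is log canonical at the generic point of
$W$ and has $W$ as a log canonical center.

Let $P$ be an ample $\QQ$-divisor on $Y_i$ such that $-(L_i+P)$ is
$\psi_i$-ample, and let $\nu\colon V\to W$ be the normalization. By
Theorem~\ref{thm:subadjunction} there is $B\ge 0$ such that
$$
K_V+B+j\nu^*H_i\qlin\nu^*(L_i+\Theta+P).
$$
The fibers of $V\to\psi_i(W)$ have positive dimension. Let $\gamma$ be
a general complete intersection curve in a component of a general
fiber. Such curves cover $V$, and $\gamma$ misses any given closed
subset of codimension $2$. In particular, $\gamma$ lies in the open set
where $V$ is smooth and the rational map $V\dashrightarrow X$ is
defined. Since $B\cdot\gamma\ge 0$, we have
$$
(K_V+j\nu^*H_i)\cdot\gamma<0.
$$

Furthermore, $H\cdot\gamma\le\nu^*H_i\cdot\gamma$. Indeed, take a
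general member of a very ample linear system $|aH|$ on $X$. Its proper
transform on $Y_i$ has class $aH_i$ and does not contain $\nu(\gamma)$,
and it meets $\gamma$ in $aH\cdot\gamma$ points that lie over $U_i$.

Let $\tilde{W}\to V$ be a resolution that maps regularly to $X$ and is
an isomorphism over the open set above. Then $K_{\tilde{W}}+jH$ is
negative on a covering family of curves. This contradicts
Proposition~\ref{prop:Fujita} applied to the closure of $W\cap U_i$
in $X$.
\end{proof}

By Lemma~\ref{lem:steps}, the set $X\setminus U_l$ has codimension
greater than $c$. For large and divisible $m$, the linear system $|mL|$
is identified with the free linear system $|mL_l|$. So it has no base
points in $U_l$. Since $L+N\qlin(t+j-r)H$, we can write
$$
|mL|+mN=f^*\mathcal{L}
$$
for a linear system $\mathcal{L}\subset|m(t+j-r)H|$ on $X$, which has no
base points in $U_l$ either. Finally, the log discrepancy of $E$ with
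respect to the klt pair $(Y,\Gamma)$ equals
$$
A(E)-\ord_E(\Delta)+\ord_E(N)>0.
$$
Hence
$\ord_E(\mathcal{L})\ge m\ord_E(N)>m(\ord_E(\Delta)-A(E))$. This
completes the proof of Proposition~\ref{prop:adjoint}.

\section{The proof of Theorem~\ref{thm:threshold}.}
\label{sec:threshold}

We keep the hypotheses of Theorem~\ref{thm:threshold} and fix $E$. Put
$\delta=\ord_E(\Delta)-A(E)$. We may assume that $\delta>0$. Let $b$ be
the largest integer such that $2b+s<n$. Then $u\le b$ and
$b+1\ge(n-s)/2$.

\begin{lemma}
\label{lem:iteration}
For every integer $c$ with $u\le c\le b$ there is an effective
$\QQ$-divisor $\Delta_c\qlin t_cH$ such that $t_c<c$, the pair
$(X,\Delta_c)$ is klt in codimension $b$, and the number
$\delta_c=\ord_E(\Delta_c)-A(E)$ satisfies
$$
\delta_c\ge\delta\sqrt{\frac{2c+s}{2u+s}}.
$$
\end{lemma}

\begin{proof}
Put $\Delta_u=\Delta$. The pair $(X,\Delta)$ is klt in codimension $t$,
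so it is klt in codimension $b$ by Lemma~\ref{lem:centers}.

Suppose that $\Delta_c$ is constructed and $c<b$. Apply
Proposition~\ref{prop:adjoint} to $\Delta_c$ and $c$. We obtain a
linear system $\mathcal{L}_c\subset|m'H|$, where
$m'=m(t_c+c+s+1-r)<m(2c+s)$. Its base locus has codimension at least
$c+1$, and
\begin{equation}
\label{eq:efficiency}
\frac{\ord_E(\mathcal{L}_c)}{m'}\ge\frac{\delta_c}{2c+s}.
\end{equation}
We may assume that $m'\ge 2$. Take a general $G\in\mathcal{L}_c$ and put
$$
\Delta_{c+1}=\Delta_c+\frac{1}{m'}G.
$$
Then $t_{c+1}=t_c+1<c+1$. By the Bertini theorem,
$\Nklt(X,\Delta_{c+1})$ lies in the union of $\Nklt(X,\Delta_c)$ and
the base locus of $\mathcal{L}_c$. So a component of
$\Nklt(X,\Delta_{c+1})$ of codimension at most $b$ would have
codimension at least $c+1>t_{c+1}$, which is excluded by
Lemma~\ref{lem:centers}. Finally,
$$
\delta_{c+1}\ge\delta_c\Bigl(1+\frac{1}{2c+s}\Bigr)
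\ge\delta_c\sqrt{\frac{2c+2+s}{2c+s}},
$$
which completes the induction.
\end{proof}

Apply Proposition~\ref{prop:adjoint} once more, now to $\Delta_b$ and
$b$. The resulting linear system $\mathcal{L}_b$ satisfies
\eqref{eq:efficiency} with $c=b$, and its base locus has codimension at
least $(n-s)/2$. Lemmas~\ref{lem:Bezout} and \ref{lem:iteration} give
$$
\frac{C}{n}A(E)\ge\frac{\delta_b}{2b+s}
\ge\frac{\delta}{\sqrt{(2b+s)(2u+s)}}
\ge\frac{\delta}{\sqrt{n(2u+s)}}.
$$
This is the inequality of Theorem~\ref{thm:threshold}.

\begin{proof}[Proof of Corollary~\ref{cor:higher}]
Let $E$ be a prime divisor over $X$ whose center lies in the base locus
of $\mathcal{M}$. Let $M\qlin H$ be the sum of $r+2$ general members of
$\mathcal{M}$ divided by $m(r+2)$. We must show that
$r\ord_E(M)\le A(E)-1$. For $t<r+1$ the pair $(X,tM)$ is klt outside of
the base locus, so it is klt in codimension $t$.

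Suppose that the center of $E$ has codimension less than $n/2$. Then
these pairs are klt at its generic point by Lemma~\ref{lem:centers}.
Hence $r\ord_E(M)\le\frac{r}{r+1}A(E)\le A(E)-1$, because
$A(E)\ge r+1$.

Otherwise $A(E)\ge n/2$. Theorem~\ref{thm:threshold} with $u=r+1$ and
$t\to r+1$ gives
$$
r\ord_E(M)\le\frac{r}{r+1}\Bigl(1+\frac{0.85}{r+1}\Bigr)A(E)
\le\Bigl(1-\frac{0.15}{r+1}\Bigr)A(E)\le A(E)-1,
$$
as required.
\end{proof}

\section{Birational superrigidity.}
\label{sec:superrigidity}

From now on $X$ satisfies the hypotheses of Theorem~\ref{thm:main} or
of Theorem~\ref{thm:third}. In particular, $-K_X\sim H$.

\begin{lemma}
\label{lem:terminal}
The group $\mathrm{Cl}(X)$ is generated by $H$. One has $A(E)\ge 3$ for
every prime divisor $E$ over $X$ whose center lies in $\Sing(X)$. In
particular, $X$ is factorial and terminal.
\end{lemma}

\begin{proof}
The graded ring $R$ is a complete intersection that is regular in
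codimension $3$. So it is factorial by Grothendieck's theorem
(Corollaire~XI.3.14 in \cite{SGA2}), which gives the first assertion.

Let $Z\subset\Sing(X)$ be the center of $E$, and let $x$ be a smooth
point of $Z$. The ideal $\mathfrak{m}_x$ is generated by the ideal of $Z$
and $\dim(Z)<s$ further elements. The log canonical threshold of the
ideal of $Z$ at $x$ is at most $A(E)$, and that of a principal ideal is
at most $1$. Thus $\lct_x(\mathfrak{m}_x)\le A(E)+s$ by
Theorem~\ref{thm:lct}(1). Lemma~\ref{lem:mult} gives
$e(\mathfrak{m}_x)\le 6^{n/2}$. Hence $\kappa n\le\sqrt{6}(A(E)+s)$, and
$A(E)\ge\kappa n/3-s\ge 4$.
\end{proof}

\begin{proposition}
\label{prop:canonical}
Let $\mathcal{M}\subset|mH|$ be a linear system without fixed components,
and let $E$ be an exceptional prime divisor over $X$ such that
$$
\frac{1}{m}\ord_E(\mathcal{M})\ge A(E)-1.
$$
Then equality holds, and $E$ is obtained by blowing up a subvariety
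$Z\not\subset\Sing(X)$ of codimension $2$ with
$\mult_Z(\mathcal{M})=m$. Moreover, there is an effective $\QQ$-divisor
$M\qlin H$ such that $(X,2M)$ is log canonical at the generic point of
$Z$ and has $Z$ as a log canonical center.
\end{proposition}

\begin{proof}
Let $M$ be the sum of three general members of $\mathcal{M}$ divided by
$3m$. Then $\ord_E(M)=\frac{1}{m}\ord_E(\mathcal{M})$, and the
coefficients of $M$ are at most $1/3$. So for every rational $0<t<2$ the
pair $(X,tM)$ is klt in codimension $t$. Apply
Theorem~\ref{thm:threshold} with $u=2$, and let $t$ tend to $2$. We obtain
\begin{equation}
\label{eq:final}
1-\frac{2}{A(E)}\le C\sqrt{\frac{s+4}{n}}.
\end{equation}

Suppose that $A(E)\ge 3$. Under the hypotheses of
Theorem~\ref{thm:third}, the right hand side of \eqref{eq:final} is at
most $1/\sqrt{10}<1/3$, which is a contradiction. Under the hypotheses of
Theorem~\ref{thm:main}, note that $\frac{3}{2}\ord_E(M)\ge A(E)$. So the
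center of $E$ lies in $\Nklt(X,\frac{3}{2}M)$, and it has codimension at
least $n/2$ by Lemma~\ref{lem:centers}. Thus $A(E)\ge n/2$, and
\eqref{eq:final} gives
$$
1-\frac{4}{n}\le\frac{24}{\sqrt{n}},
$$
which is false for $n\ge 600$.

The number $A(E)$ is an integer, so $A(E)=2$. By
Lemma~\ref{lem:terminal}, the center $Z$ of $E$ is not contained in
$\Sing(X)$. Therefore $Z$ has codimension $2$, and $E$ is obtained by
blowing up $Z$. For $t<2$ the pair $(X,tM)$ is klt at the generic point of
$Z$ by Lemma~\ref{lem:centers}. So $(X,2M)$ is log canonical there, and
$\mult_Z(M)\le 1$. We have $\mult_Z(M)\ge 1$ by assumption, and all
assertions follow.
\end{proof}

Thus the pair $(X,\frac{1}{m}\mathcal{M})$ is canonical for every linear
system $\mathcal{M}\subset|-mK_X|$ without fixed components. By the
Noether--Fano--Iskovskikh inequality (see \S 4 in \cite{Ch04}), this
implies that $X$ is birationally superrigid. The group $\mathrm{Aut}(X)$
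is a linear algebraic group, and it is finite because $X$ is not ruled.
This proves Theorem~\ref{thm:main} and the corresponding part of
Theorem~\ref{thm:third}.

\section{Fibrations and Fano models.}
\label{sec:fibrations}

It remains to prove Theorem~\ref{thm:second} and the rest of
Theorem~\ref{thm:third}. We keep the assumptions of
Section~\ref{sec:superrigidity}. Let $\mathcal{M}\subset|mH|$ be a linear
system without fixed components such that $(X,\frac{1}{m}\mathcal{M})$ is
not terminal, and let $Z$ and $M$ be given by
Proposition~\ref{prop:canonical}. By a linear form we mean a linear
combination of the variables of weight $1$.

\begin{lemma}
\label{lem:linear}
There are two linearly independent linear forms that vanish on $Z$.
\end{lemma}

\begin{proof}
We examine the borderline case of Lemma~\ref{lem:forms} with $c=2$. Let
$\bar{V}$ be the normalization of $Z$. Fix $l\gg 0$ and a rational number
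$0<\epsilon<1/(l^{n-5}H^{n-2}\cdot Z)$.
Theorem~\ref{thm:subadjunction} applied to $(X,2M)$ gives $B\ge 0$ such
that
$$
D=K_{\bar{V}}+B+H\qlin(2+\epsilon)H.
$$
Let $S\subset\bar{V}$ be the intersection of $n-5$ general members of
$|lH|$. Then $S$ is a normal 3-fold that maps to $U$, and
$\epsilon H^3\cdot S<1$. Since $l\gg 0$, a linear form that vanishes on
$S$ vanishes on $Z$.

Consider the section $\sigma_S$ from \eqref{eq:section}. The bundles
$\mathcal{K}_1$ and $\mathcal{K}_2$ in \eqref{eq:Koszul} are sums of line
bundles $\OO_U(-e)$ with $e\ge 3$, and $eH-D$ is ample for such $e$. So by
the Kawamata--Viehweg theorem, $\sigma_S$ lifts to a section of the pull
back of $\Lambda^2\mathcal{V}$ twisted by $\lfloor\mu^*D\rfloor$. The
nonzero components of this lift are rational functions $\phi_{ij}$ on $S$
such that
$$
\mathrm{div}(\phi_{ij})+\lfloor D|_S\rfloor-(a_i+a_j)H\ge 0.
$$
The number $\lfloor D|_S\rfloor\cdot H^2$ is an integer that does not
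exceed $(2+\epsilon)H^3\cdot S$, so it is at most $2H^3\cdot S$. Hence
$\phi_{ij}\ne 0$ implies that $a_i=a_j=1$ and
$\mathrm{div}(\phi_{ij})=2H-\lfloor D|_S\rfloor$. Thus all $\phi_{ij}$ are
constant multiples of one function.

So there is a nonzero constant skew-symmetric matrix $(c_{ij})$, indexed
by the variables of weight $1$, such that the image of
$\sum c_{ij}\,dx_i\wedge dx_j$ in $\Lambda^2\mathcal{E}(2)|_S$ lies in
$\Omega^2_U(2)|_S$. Contracting with the Euler vector field, we see that
$\sum c_{ij}x_i\,dx_j$ maps to zero in $\mathcal{E}(2)|_S$. Therefore it
is a section of $\mathcal{N}(2)|_S=\bigoplus\OO_S(2-d_j)$. This means that
on $S$ it equals $dq$, where $q$ is a linear combination with constant
coefficients of those $f_j$ that have degree $2$.

The polynomial $q$ is a quadratic form in the variables of weight $1$,
possibly zero. Write $dq=\sum q_{ij}x_i\,dx_j$ with $(q_{ij})$ symmetric.
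Then all linear forms $\sum_i(c_{ij}-q_{ij})x_i$ vanish on $Z$. The matrix
$(c_{ij}-q_{ij})$ is nonzero, since its skew-symmetric part is nonzero. If
it had rank $1$, then taking its symmetric part would show that $q$ is a
product of two nonzero linear forms. This is impossible, because $R$ is a
domain and the $f_j$ have no linear terms. So the rank is at least $2$.
\end{proof}

\begin{lemma}
\label{lem:pencil}
The linear system $\mathcal{M}$ is composed from a pencil in $|H|$.
\end{lemma}

\begin{proof}
Let $\ell_1$, $\ell_2$ be the forms given by Lemma~\ref{lem:linear}. The
divisor $\ell_1=0$ is not singular along any complete curve in $U$.
Indeed, on such a curve $d\ell_1$ would be a nonzero section of
$\mathcal{N}(1)$, which is a sum of negative line bundles. Hence the
singular locus of this divisor has dimension at most $s$. By
Grothendieck's theorem, $R/(\ell_1)$ is a factorial domain. The element
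$\ell_2$ of this ring has degree $1$, so it is prime. Thus $Z$ is the
scheme $\ell_1=\ell_2=0$, and $H^{n-2}\cdot Z=H^n$.

Let $F$ be a member of the pencil spanned by $\ell_1$ and $\ell_2$. It is a
prime divisor by Lemma~\ref{lem:terminal}. Suppose that $G\in\mathcal{M}$
does not contain $F$. Then $G\cdot F\ge mZ$, because $\mult_Z(G)\ge m$.
These two cycles have the same degree, so $G\cap F=Z$. It follows that
every member of $\mathcal{M}$ is a union of members of the pencil.
\end{proof}

Let $\rho\colon X\dashrightarrow V$ be a birational map to a Fano variety
with canonical singularities, and let $\mathcal{M}\subset|mH|$ be the
proper transform of a very ample linear system $|-lK_V|$ with $l\gg 0$.
Then $\mathcal{M}$ is not composed from a pencil. So
$(X,\frac{1}{m}\mathcal{M})$ is terminal by Lemma~\ref{lem:pencil}. By the
version of the Noether--Fano--Iskovskikh inequality for canonical Fano
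varieties (see \S 4 in \cite{Ch04}), this implies that $\rho$ is an
isomorphism.

Finally, let $X\dashrightarrow B$ be as in Theorem~\ref{thm:second}(2), and
let $\tau\colon Y\to B$ be its resolution with $Y$ smooth. Take a very ample
divisor $P$ on $B$, and let $\mathcal{M}\subset|mH|$ be the proper transform
of $|\tau^*P|$. Suppose that $(X,\frac{1}{m}\mathcal{M})$ is terminal. Then
$(X,\lambda\mathcal{M})$ is canonical for some rational $\lambda>1/m$, and
$K_X+\lambda\mathcal{M}$ is ample. Hence $K_Y+\lambda\tau^*P$ is big, so the
general fiber of $\tau$ is of general type, contrary to the assumption.

Therefore $\mathcal{M}$ is composed from a pencil in $|-K_X|$ by
Lemma~\ref{lem:pencil}. The map $X\dashrightarrow B$ factors through the map
$X\dashrightarrow\PP^1$ given by this pencil. The induced map $\PP^1\to B$
is birational, because the general fiber of $\tau$ is irreducible. This
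completes the proofs of Theorems~\ref{thm:second} and \ref{thm:third}.

\begin{thebibliography}{99}

\bibitem{AS}
U.~Angehrn, Y.-T.~Siu, \emph{Effective freeness and point separation for
adjoint bundles}, Invent. Math. \textbf{122} (1995), 291--308.

\bibitem{BCHM}
C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, \emph{Existence of minimal
models for varieties of log general type}, J. Amer. Math. Soc.
\textbf{23} (2010), 405--468.

\bibitem{BBP}
S.~Boucksom, A.~Broustet, G.~Pacienza, \emph{Uniruledness of stable base
loci of adjoint linear systems with and without Mori theory},
arXiv:0902.1142.

\bibitem{Ch04}
I.~Cheltsov, \emph{Birationally superrigid cyclic triple spaces},
arXiv:math/0410558.

\bibitem{dF13}
T.~de~Fernex, \emph{Birationally rigid hypersurfaces}, Invent. Math.
\textbf{192} (2013), 533--566; erratum, \textbf{203} (2016), 675--680.

\bibitem{dFEM}
T.~de~Fernex, L.~Ein, M.~Musta\c{t}\u{a}, \emph{Multiplicities and log
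canonical threshold}, J. Algebraic Geom. \textbf{13} (2004), 603--615.

\bibitem{FH}
O.~Fujino, K.~Hashizume, \emph{Adjunction and inversion of adjunction},
Nagoya Math. J. \textbf{249} (2023); arXiv:2105.14531.

\bibitem{SGA2}
A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et
th\'eor\`emes de Lefschetz locaux et globaux (SGA~2)}, North-Holland, 1968.

\bibitem{HJ}
C.~Hacon, C.~Jiang, \emph{On Fujita invariants of subvarieties of a
uniruled variety}, arXiv:1604.01867.

\bibitem{IsMa71}
V.~Iskovskikh, Yu.~Manin, \emph{Three-dimensional quartics and
counterexamples to the L\"uroth problem}, Mat. Sb. \textbf{86} (1971),
140--166.

\bibitem{Ka91}
Y.~Kawamata, \emph{On the length of an extremal rational curve}, Invent.
Math. \textbf{105} (1991), 609--611.

\bibitem{Ka98}
Y.~Kawamata, \emph{Subadjunction of log canonical divisors, II}, Amer. J.
Math. \textbf{120} (1998), 893--899.

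\bibitem{KM}
J.~Koll\'ar, S.~Mori, \emph{Birational geometry of algebraic varieties},
Cambridge University Press, 1998.

\bibitem{Liu18}
Y.~Liu, \emph{The volume of singular K\"ahler--Einstein Fano varieties},
Compos. Math. \textbf{154} (2018), 1131--1158.

\bibitem{LZ}
Y.~Liu, Z.~Zhuang, \emph{Birational superrigidity and K-stability of
singular Fano complete intersections}, arXiv:1803.08871.

\bibitem{PrSh}
V.~Przyjalkowski, C.~Shramov, \emph{Bounds for smooth Fano weighted
complete intersections}, Commun. Number Theory Phys. \textbf{14} (2020);
arXiv:1611.09556.

\bibitem{Pu03}
A.~Pukhlikov, \emph{Birationally rigid iterated Fano double covers},
arXiv:math/0310268.

\bibitem{Pu04}
A.~Pukhlikov, \emph{Birationally rigid Fano cyclic covers},
arXiv:math/0411198.

\bibitem{Pu11}
A.~Pukhlikov, \emph{Birationally rigid Fano complete intersections. II},
arXiv:1110.2052.

\bibitem{Su17}
F.~Suzuki, \emph{Birational rigidity of complete intersections},
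arXiv:1507.00285.

\bibitem{Ta06}
S.~Takagi, \emph{Formulas for multiplier ideals on singular varieties},
Amer. J. Math. \textbf{128} (2006), 1345--1362.

\bibitem{Tak08}
S.~Takayama, \emph{On the uniruledness of stable base loci}, J.
Differential Geom. \textbf{78} (2008), 521--541.

\bibitem{XZ}
C.~Xu, Z.~Zhuang, \emph{Uniqueness of the minimizer of the normalized
volume function}, Camb. J. Math. \textbf{9} (2021), 149--176.

\bibitem{Zh20}
Z.~Zhuang, \emph{Birational superrigidity and K-stability of Fano complete
intersections of index one} (with an appendix written jointly with
C.~Stibitz), Duke Math. J. \textbf{169} (2020); arXiv:1802.08389.

\end{thebibliography}

\end{document}
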